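\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\AH}{\mathcal{AH}}
\newcommand{\RH}{\mathcal{RH}}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Volume growth of bounded moduli spaces]{Volume growth of the moduli spaces of unmarked bounded positive $\PGL(n,\R)$ representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

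\begin{abstract}
Let $n\geq3$ and let $S_{g,m}$ be a closed or bordered surface of negative Euler characteristic. We study the moduli space of unmarked positive $\PGL(n,\R)$ representations with fixed boundary simple root lengths. Write $2d$ for its dimension. We prove that the subset of area at most $t$ has Goldman symplectic volume asymptotic to a positive multiple of $t^d$. We also prove that the subset on which ratios of simple root lengths are at most $t$ has volume $O(t^d)$. The two subsets are linked by a Gauss--Bonnet identity for Liouville currents.
\end{abstract}

\maketitle

\section{Introduction}
Mirzakhani \cite{Mir07} proved that the Weil--Petersson volume of the moduli space of bordered hyperbolic surfaces depends polynomially on the boundary lengths. In higher Teichm\"uller theory this moduli space is replaced by
\[\mathcal H_n(S)(\bL):=\Pos_n(S)(\bL)/\Mod(S).\]
Here $S=S_{g,m}$, and $\Pos_n(S)(\bL)$ is the space of positive $\PGL(n,\R)$ representations with boundary simple root lengths $\bL\in\R_{>0}^{(n-1)m}$. Its dimension is $2d$, where
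\[d:=(n^2-1)(g-1)+\tfrac12n(n-1)m.\]
For $n\geq3$ the Goldman symplectic volume is infinite \cite{LM09,CJ23}. For closed surfaces, even the thick part has infinite volume \cite{AKKLJ26}. One therefore asks how the volume grows along natural exhaustions.

The earlier results known to us all concern $n=3$. Sun \cite{Sun20} defined a subset $\mathcal H^t(S)(\bL)$ by imposing the bound $t$ on four kinds of invariants: triple ratios, bulging invariants, twist-bulging parameters and the ratios $\ell_2/\ell_1$. For $m>0$ he bounded its volume by a polynomial in $(t,\bL)$ of degree at most $28g-28+14m$. He also proposed the subset of bounded canonical area, and asked for the top term of its volume. Li, Liu, Su and Sun \cite{LLSS26} proved polynomial upper bounds for that subset; we know their work through the account in \cite{Cao26}. For closed surfaces, Cao \cite{Cao26} showed that the volume of a sublevel set of the Blaschke area is an explicit polynomial of degree at most $8g-8$. His proof rests on the Labourie--Loftin parametrization, a rank two phenomenon.

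We treat every $n\geq3$ and $m\geq0$, and we consider two exhaustions (Definition \ref{defn:sets}):
\begin{enumerate}
\item $\RH^t_n(S)(\bL)$, on which $\ell_j(\gamma)/\ell_k(\gamma)\leq t$ for all $j,k$ and all non-peripheral $\gamma\neq1$. For $n=3$ this keeps just one of Sun's four conditions, so it contains $\mathcal H^t(S)(\bL)$.
\item $\AH^t_n(S)(\bL)$, on which the area, defined as the self-intersection of the Liouville current, is at most $t$.
\end{enumerate}
Let $|\bL|$ be the sum of the entries of $\bL$. Let $q(\bL)$ be the largest ratio of two simple root lengths of the same boundary component. If $m=0$, put $|\bL|=0$ and $q(\bL)=1$.

\begin{thm}[Main Theorem: Theorems \ref{thm:upper} and \ref{thm:limit}]\label{thm:main}
Let $n\geq3$ and $2g-2+m>0$. There is $C=C(n,g,m)$ such that the following hold for all $\bL\in\R_{>0}^{(n-1)m}$ and $t\geq1$.
\begin{enumerate}
\item The set $\RH^t_n(S)(\bL)$ is empty unless $q(\bL)\leq t$, and
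\[\Vol\RH^t_n(S)(\bL)\leq C\,t^d\left(1+|\bL|^2+|\bL|\log q(\bL)\right)^d.\]
\item $\Vol\AH^t_n(S)(\bL)\leq C\,(t+|\bL|^2)^d$.
\item The limit $\lim_{t\to\infty}t^{-d}\Vol\AH^t_n(S)(\bL)$ exists and lies in $[1/C,C]$.
\end{enumerate}
For $n=3$, statements (2) and (3) also hold for the canonical area of \cite{Sun20}.
\end{thm}

For $n=3$, statement (1) implies the main theorem of \cite{Sun20}. It lowers the total degree to $24g-24+9m$, and the degree in $t$ for fixed $\bL$ to $8g-8+3m$. Statement (3) shows that the top term asked for in \cite{Sun20} exists and has degree exactly $8g-8+3m$. Integration by parts gives the following.

\begin{cor}
The function $(1+\Area)^{-p}$ is integrable over $\mathcal H_n(S)(\bL)$ if and only if $p>d$.
\end{cor}

We use neither McShane identities nor localization. There are three main tools:
\begin{enumerate}
\item (Theorem \ref{thm:GB}) a Gauss--Bonnet identity, which bounds the area linearly in terms of the ratios $\ell_j/\ell_k$;
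\item (Lemmas \ref{lem:pants} and \ref{lem:twist}) linear bounds for the coordinates in terms of lengths, which remain uniform as pants curves shrink;
\item (Proposition \ref{prop:marking}) a length--area argument, which provides a short marking for each representation of bounded area.
\end{enumerate}

Two questions are left open.
\begin{enumerate}
\item Is the exponent $d$ also optimal for $\RH^t_n(S)(\bL)$?
\item What is the limit in (3), and is it independent of $\bL$?
\end{enumerate}

\section{Positive representations}
Throughout, $S$ is compact and oriented, with boundary components $\alpha_1,\dots,\alpha_m$. The group $\Mod(S)$ preserves each of them setwise, and volumes of quotients are orbifold volumes. The letter $C$ denotes constants depending only on $n$ and $S$, while $C_\eta$ may also depend on a curve $\eta$.

Matrices are scaled to have determinant $\pm1$. If $\lambda_1\geq\dots\geq\lambda_n$ are the moduli of the eigenvalues of $\rho(\gamma)$, we put
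\[\ell_k(\gamma):=\log(\lambda_k/\lambda_{k+1}),\qquad \ell(\gamma):=\textstyle\sum_k\ell_k(\gamma)=\log(\lambda_1/\lambda_n).\]

\subsection{Total positivity}
Let $F_\pm$ be the flags with $F_+^k=\langle e_1,\dots,e_k\rangle$ and $F_-^k=\langle e_{n-k+1},\dots,e_n\rangle$. Let $U_{\geq0}$ be the set of upper unitriangular matrices with non-negative minors. Let $U_{>0}$ be the subset on which every minor that is not forced to vanish is positive. The first two facts below are in \cite{Lus94}. The third follows from the $2\times2$ minors.
\begin{itemize}
\item[(T1)] $U_{\geq0}U_{>0}U_{\geq0}\subset U_{>0}$. An element $u\in U_{\geq0}$ lies in $U_{>0}$ if and only if $uF_-$ is transverse to $F_-$.
\item[(T2)] $U_{>0}F_-=U_{>0}^{\top}F_+$. The subspaces of such a flag have positive Pl\"ucker coordinates.
\item[(T3)] If $u\in U_{\geq0}$ and $i<j$, then $0\leq u_{ij}\leq u_{i,i+1}\cdots u_{j-1,j}$.
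\end{itemize}

\begin{defn}[\cite{FG06}]
Let $\xi$ be a map from a subset of an oriented circle to the flag variety, and let $x\neq y$ be points of its domain. The map is \emph{positive} if in some basis $\xi(x)=F_+$ and $\xi(z)=u(z)F_-$ for $z\neq x$, where $u(z)$ is upper unitriangular, $u(y)=1$, and
\[u(z)^{-1}u(z')\in U_{>0}\quad\text{whenever }z<z'\]
in the linear order on the complement of $x$. Such a basis is \emph{adapted} to $(x,y)$.
\end{defn}
Positivity does not depend on $x$, $y$ or the orientation. Projectively, an adapted basis is unique up to positive diagonal matrices. A representation is positive if it has an equivariant positive map on the boundary at infinity.

\subsection{Doubling}
Fix a hyperbolic metric on $S$ in which each $\alpha_i$ is a geodesic of length $1$. Let $\Sigma$ be the double of $S$ if $m>0$, and let $\Sigma=S$ if $m=0$. Put $\Gamma=\pi_1(\Sigma)$.

The lifts of $\partial S$ to $\mathbb H^2=\widetilde\Sigma$ are called \emph{mirrors}, and the regions between them are called \emph{tiles}. Let $\widehat\Gamma\supset\Gamma$ be generated by $\pi_1(S)$ and the reflections $r_i$ in the axes of the $\alpha_i$. We extend $\rho\in\Pos_n(S)(\bL)$ to $\widehat\Gamma$ by letting $\rho(r_i)$ be $J=\operatorname{diag}(1,-1,1,\dots)$ in the ordered eigenbasis of $\rho(\alpha_i)$.

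By \cite[Section 9]{LM09}, $\rho|_\Gamma$ is a Hitchin representation. By \cite{Lab06,FG06} it is discrete and faithful, and it has a continuous equivariant positive map $\xi$ defined on $\partial\mathbb H^2$. This map has the following properties.
\begin{itemize}
\item It sends the attracting and repelling points $\gamma^\pm$ to the attracting and repelling flags of $\rho(\gamma)$. In particular it is $\widehat\Gamma$-equivariant.
\item For distinct $x_i$ and $\sum k_i\leq n$, the sum $\sum\xi^{k_i}(x_i)$ is direct.
\item It varies continuously with the Hitchin representation \cite{GW12}.
\end{itemize}

\subsection{Geodesic currents}
A \emph{current} is a $\Gamma$-invariant Radon measure on ordered pairs of distinct points of $\partial\mathbb H^2$. Weighted oriented closed geodesics are dense among currents \cite{Sig72}. The intersection number $i$ is computed after forgetting orientations.

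By \cite{Bon88}, $i$ is continuous, the space of projective currents is compact, and $\{\nu:i(\nu,\eta_0)\leq1\}$ is compact for a filling curve $\eta_0$. By \cite{Ota90}, an unoriented current is determined by its intersection numbers with closed curves.

The \emph{$\nu$-length} of a geodesic segment is the $\nu$-measure of the set of geodesics that meet a given lift of it. If $\eta$ is homotopic to a concatenation of segments, then $i(\nu,\eta)$ is at most the sum of their $\nu$-lengths.

\section{Bounded moduli spaces}
In this section we define the two subsets and show that bounded ratios force bounded area.

\subsection{Liouville currents}
The currents below come from Labourie's cross ratios and are studied in \cite{BCLS18,MZ19}. We need their infinitesimal description.

In an adapted basis put $\tau_k(z)=u(z)_{k,k+1}$ and $\tau=\sum\tau_k$. These functions are continuous and strictly increasing. For nearby $z<z'$, (T3) gives
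\[u(z)^{-1}u(z')=1+\sum_k(\tau_k(z')-\tau_k(z))E_{k,k+1}+O\big((\tau(z')-\tau(z))^2\big).\]
So $\xi$ is locally bi-Lipschitz in the parameter $\tau$, and these parameters define a $\Gamma$-invariant Lipschitz structure on the circle. At almost every point, the derivative of $\xi^k$ lies in $\xi^{k+1}$.

Let $\widetilde M$ be the set of triples $(x,y,z)$ with $y<z$ in the complement of $x$. The quotient $M=\widetilde M/\Gamma$ is homeomorphic to $T^1\Sigma$. Let $f(x,y,z)\in\PGL(n,\R)$ be the basis adapted to $(x,y)$ in which $\xi^1(z)=[1:\dots:1]$. The map $f$ is equivariant and locally Lipschitz. Write
\[W:=f^{-1}df=W_x\,dx+W_y\,dy+W_z\,dz.\]
Varying one point does not move the flags at the other two. Hence, almost everywhere:
\begin{itemize}
\item $W_z$ is diagonal;
\item $W_y$ is upper bidiagonal, with superdiagonal entries $q_k\geq0$;
\item $W_x$ is lower bidiagonal, with subdiagonal entries $-p_k\leq0$.
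\end{itemize}
The last sign follows from (T2), by moving $x$ backwards.

Let $[x,y]_k=|\xi^k(x)\wedge\xi^{n-k}(y)|$, computed with local Lipschitz choices of Pl\"ucker vectors. Differentiating in the basis $f$ gives $\partial_x\partial_y\log[x,y]_k=p_kq_k$. Thus $\omega_k:=p_kq_k\,dx\,dy$ is a current without atoms. For disjoint arcs $I$ with ends $x,x'$ and $I'$ with ends $y,y'$,
\begin{equation}\label{eq:box}
\omega_k(I\times I')=\left|\log\frac{[x,y]_k\,[x',y']_k}{[x,y']_k\,[x',y]_k}\right|.
\end{equation}
For $k=1$, $x'=\gamma x$ and $\{y,y'\}=\{\gamma^\pm\}$, this number is $\ell(\gamma)$. The axis of $\gamma$ can be crossed in two directions. So the \emph{Liouville current} $\mu_\rho:=\omega_1/2$ satisfies
\[i(\mu_\rho,\gamma)=\ell(\gamma)\qquad(\gamma\in\Gamma).\]

Next we extend $\ell_k$ to currents. Let $h_k(x,y,z)$ be the logarithm of the ratio of the $k$-th and $(k+1)$-th coordinates of $\xi^1(z)$, in a basis adapted to $(x,y)$. It is defined up to a function of $(x,y)$. It is injective in $z$, since $\xi^{k-1}(x)+\xi^{n-k-1}(y)+\xi^1(z)+\xi^1(z')$ is direct. For $(x,y)=(\gamma^+,\gamma^-)$ it grows by $\ell_k(\gamma)$ from $z$ to $\gamma z$. By connectedness it is always increasing in $z$. Put
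\[\ell_k(\nu):=\int_M d_zh_k\;d\nu(x,y).\]
This is linear and continuous in $\nu$, positive for $\nu\neq0$, and equal to $\ell_k(\gamma)$ on a closed geodesic. By density, $\ell(\nu):=\sum_k\ell_k(\nu)=i(\mu_\rho,\nu)$.

\begin{defn}\label{defn:sets}
The \emph{area} of $\rho$ is $\Area(\rho):=i(\mu_\rho,\mu_\rho)=\ell(\mu_\rho)$. Let $mL(\rho)$ be the supremum of $\ell_j(\gamma)/\ell_k(\gamma)$ over all $j,k$ and all non-trivial non-peripheral $\gamma\in\pi_1(S)$. We define
\[\AH^t_n(S)(\bL):=\{\Area\leq t\},\qquad\RH^t_n(S)(\bL):=\{mL\leq t\}\]
as subsets of $\mathcal H_n(S)(\bL)$.
\end{defn}
Up to a constant, the area is the Liouville volume of $\rho|_\Gamma$ defined in \cite{BCLS18}. Compactness of the projective currents gives $mL(\rho)<\infty$, so both families are exhaustions.

If $\alpha$ is a boundary element and $\gamma\notin\langle\alpha\rangle$, then $\frac1j\gamma\alpha^j\to\alpha$ as currents. So $mL(\rho)$ bounds the ratios of peripheral elements too. In particular $q(\bL)\leq mL(\rho)$.

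\begin{remark}
As defined in \cite[Definition 3.12]{Sun20}, $\mathcal H^t(S)(\bL)$ has measure zero when $g\geq1$. Indeed, its conditions apply to every pair of pants, so \cite[Lemma 4.2]{Sun20} gives $|\ell_1-\ell_2|\leq4t$ on all simple closed curves. Apply this to $\delta\gamma^j$, where the simple curves $\delta,\gamma$ cross once, and let $j\to\infty$. We get $\ell_1(\gamma)=\ell_2(\gamma)$. For this reason we work with the larger set $\RH^t_n$, and we do not use the comparisons of subsets stated in \cite[Section 3]{Sun20}.
\end{remark}

\subsection{A Gauss--Bonnet identity}
The area $\ell(\mu_\rho)$ is an unbounded function of $\rho$. In contrast, the next theorem bounds $\ell_1(\mu_\rho)$. Its proof uses the classical rigidity of Chern--Simons invariants of flat connections.

\begin{thm}\label{thm:GB}
Every Hitchin representation of $\Gamma$ satisfies
\[\sum_{k=1}^{n-1}\ell_k(\omega_k)=\frac{\pi^2}{3}\,n(n^2-1)\,|\chi(\Sigma)|.\]
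\end{thm}
\begin{proof}
The diagonal part of $[W_x,W_y]$ is $\sum_kp_kq_k(E_{kk}-E_{k+1,k+1})$. The $k$-th and $(k+1)$-th diagonal entries of $W_z$ differ by $\partial_zh_k$. Hence
\[\tr(W^3)=3\tr([W_x,W_y]W_z)\,dx\,dy\,dz=3\sum_kp_kq_k\,\partial_zh_k\,dx\,dy\,dz.\]
So the left side of the identity is $\frac13\int_M\tr(W^3)$.

The form $\tr(W^3)$ is the pullback of the closed Cartan $3$-form under the map $M\to\rho(\Gamma)\backslash\PGL(n,\R)$ induced by $f$. Stokes' theorem holds for Lipschitz chains, so the integral is the value of a cohomology class on the image of $[M]$. We may therefore compute it with the usual smooth structure of $M$, and with any smooth map equivariantly homotopic to $f$.

Join $\rho$ to an $n$-Fuchsian representation by a smooth path of Hitchin representations. The maps $f$ form a continuous section of a smooth bundle over $[0,1]\times M$. Replace it by a homotopic smooth section. We obtain a smooth family of $1$-forms $W$ on $M$ with $dW+W\wedge W=0$. The derivative of $\tr(W^3)$ along the path is
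\[3\tr(W^2\wedge\dot W)=3\,d\tr(W\wedge\dot W).\]
Thus the integral is constant.

At an $n$-Fuchsian point, $\omega_k=k(n-k)\,dx\,dy/(x-y)^2$ and $d_zh_k$ is hyperbolic arc length along the geodesic $(x,y)$. The product of $dx\,dy/(x-y)^2$ with arc length is half the standard volume of $T^1\Sigma$, so its mass is $2\pi^2|\chi(\Sigma)|$. Finally, $\sum_kk(n-k)=n(n^2-1)/6$.
\end{proof}

\subsection{Bounded ratios imply bounded area}
When $m>0$, the number $mL(\rho)$ only sees curves in $S$, while $\mu_\rho$ lives on $\Sigma$. We will push curves into $S$ by trading each crossing of a mirror for a bounded number of turns around it. For a conjugate $\alpha$ of some $\alpha_i^{\pm1}$, put
\[\kappa_\alpha:=1+\ell(\alpha)+\log^+\big(1/\min_k\ell_k(\alpha)\big).\]
Let $r$ be the reflection in the axis of $\alpha$, let $R=\rho(r)$, and let $H$ be a component of $\partial\mathbb H^2\setminus\{\alpha^\pm\}$. Orthogonal projection to the axis identifies $H$ with $\R$, and $\alpha$ acts as a unit translation.

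\begin{lem}\label{lem:Q}
Let $x,y\in H$, and let $X,Y$ be Pl\"ucker vectors of $\xi^k(x)$ and $\xi^{n-k}(y)$.
\begin{enumerate}
\item For $j\in\mathbb Z$, the ratio $|R\rho(\alpha)^jX\wedge Y|/|RX\wedge Y|$ lies between $e^{-n|j|\ell(\alpha)}$ and $e^{n|j|\ell(\alpha)}$.
\item If $x$ and $y$ are at distance at least $n^2$, then $Q(x,y):=|X\wedge Y|/|RX\wedge Y|$ lies between $e^{-C\kappa_\alpha}$ and $1$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a basis adapted to $(\alpha^+,\alpha^-)$, for the orientation in which $H=\{z>\alpha^-\}$. Then $\rho(\alpha)$ is diagonal and $R=\pm J$. The signs of $J$ cancel those of the wedge product, so (T2) gives
\[|RX\wedge Y|=\sum_I|X_IY_{I^c}|.\]
This proves (1) and $Q\leq1$.

By \eqref{eq:box}, $Q^2=\exp(-\omega_k(I_x\times I_y))$, where $I_x$ and $I_y$ are the disjoint arcs with ends $x,rx$ and $y,ry$. So $Q$ does not decrease as $x$ moves away from $y$. Replacing $\alpha$ by $\alpha^{-1}$ if necessary, we may assume $x=\alpha^{n^2}y$.

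Now take a basis adapted to $(\alpha^+,y)$, for the orientation in which $\alpha y>y$. Then $B:=\rho(\alpha)=u\cdot\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with $u\in U_{>0}$. Rescale the basis so that all $u_{i,i+1}=1$. By (T3), $\|B\|\leq Ce^{\ell(\alpha)}$. Lagrange interpolation gives
\[R=\sum_i\pm\prod_{j\neq i}\frac{B-\lambda_j}{\lambda_i-\lambda_j},\]
and $|\lambda_i-\lambda_j|\geq e^{-\ell(\alpha)}\min_k\ell_k(\alpha)$. Hence $\|R\|\leq e^{C\kappa_\alpha}$. We may take $Y=e_{k+1}\wedge\dots\wedge e_n$ and $X=B^{n^2}(e_{n-k+1}\wedge\dots\wedge e_n)$. Then $|RX\wedge Y|\leq e^{C\kappa_\alpha}$.

The number $|X\wedge Y|$ is the upper right $k\times k$ minor of $B^{n^2}$. Join $\{1,\dots,k\}$ to $\{n-k+1,\dots,n\}$ by a chain of $k$-element sets in $n^2$ steps, each of which does nothing or raises one index by one. The minor of $u$ belonging to each step equals $1$. All minors of $B$ are non-negative, so the Cauchy--Binet formula gives $|X\wedge Y|\geq e^{-n^3\ell(\alpha)}$.
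\end{proof}

\begin{lem}\label{lem:push}
For every non-trivial $\gamma\in\Gamma$ there is a non-trivial $\gamma'\in\pi_1(S)$ such that, for all $k$,
\[\left|\ell_k(\gamma)-\tfrac12\ell_k(\gamma')\right|\leq C\sum_i\kappa_{\alpha_i}\,i(\gamma,\alpha_i).\]
\end{lem}
\begin{proof}
Consider the tree dual to the mirrors, and give the edge of the axis of $\alpha$ the length $\kappa_\alpha$. Let $\|a\|$ be the translation length of $a\in\widehat\Gamma$ on this tree. The sum in the statement is $\|\gamma\|$.

Let $a\in\widehat\Gamma$ be a translation or glide reflection whose axis crosses a mirror $\mathfrak m$. Let $\alpha,r,H$ belong to $\mathfrak m$, with $a^+\in H$. We claim that there is a translation or glide reflection $b\in\widehat\Gamma$ with
\begin{equation}\label{eq:step}
\|b\|\leq\|a\|-\kappa_\alpha,\qquad|\ell_k(b)-\ell_k(a)|\leq C\kappa_\alpha\quad\text{for all }k.
\end{equation}
Granting this, start from $\gamma$ and iterate. Since $\kappa_\alpha\geq1$, we reach an element whose axis crosses no mirror. Its square preserves a tile, so it is conjugate to an element $\gamma'\in\pi_1(S)$ as required.

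We take $b=ar\alpha^j$ for a suitable $j$. Let $v$ be the tile adjacent to $\mathfrak m$ on the side of $H$. The axis of $a$ in the tree passes through $rv,v,arv$ in this order, and $bv=arv$. This gives the first inequality of \eqref{eq:step} for every $j$.

To choose $j$, consider two mirrors at distance $D$ and an ideal point between them. Let $\sigma,\sigma'$ be the distances from its projections on the two mirrors to the feet of their common perpendicular. Placing the mirrors at $|z|=1$ and $|z|=e^D$ in the upper half-plane, we find
\begin{equation}\label{eq:tanh}
\tanh(\sigma/2)\tanh(\sigma'/2)=e^{-D}.
\end{equation}
Ideal points behind the second mirror have $\tanh(\sigma/2)\leq e^{-D}$. Since $D$ is bounded below, we can fix $\sigma_0$ such that $\tanh^2(\sigma_0/2)>e^{-D}$ for all pairs of mirrors.

The mirrors $ar\mathfrak m$ and $(ar)^{-1}\mathfrak m$ both lie on the side of $H$. Let $o,o'\in\R\cong H$ be the feet on $\mathfrak m$ of the perpendiculars to them. By \eqref{eq:tanh}, $ar$ sends points of $H$ at distance at least $\sigma_0$ from $o'$ into the interior of $I=[o-\sigma_0,o+\sigma_0]$. Choose $j$ with $|j|\leq2\sigma_0+n^2+1$ such that $\alpha^jI$ is at distance at least $\sigma_0+n^2$ from $o'$. Then $b$ maps $I$ into its interior. So $b$ is a translation or glide reflection, and $b^+\in I$. The point $ra^-$ lies behind $(ar)^{-1}\mathfrak m$, hence within $\sigma_0$ of $o'$. Thus $\alpha^jb^+$ and $ra^-$ are at distance at least $n^2$.

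Let $X,Y$ be Pl\"ucker vectors of $\xi^k(b^+)$ and $\xi^{n-k}(ra^-)$, and write $\Lambda_k=\lambda_1\cdots\lambda_k$. Since $RY$ represents $\xi^{n-k}(a^-)$,
\[\Lambda_k(b)\,|X\wedge RY|=|\rho(a)R\rho(\alpha)^jX\wedge RY|=\Lambda_k(a)\,|\rho(\alpha)^jX\wedge Y|.\]
Therefore
\[\frac{\Lambda_k(b)}{\Lambda_k(a)}=Q(\alpha^jb^+,ra^-)\cdot\frac{|R\rho(\alpha)^jX\wedge Y|}{|RX\wedge Y|}.\]
Lemma \ref{lem:Q} now gives the second inequality of \eqref{eq:step}.
\end{proof}

\begin{prop}\label{prop:ratio}
Every $\rho\in\Pos_n(S)(\bL)$ satisfies
\[\Area(\rho)\leq C\,mL(\rho)\left(1+|\bL|^2+|\bL|\log q(\bL)\right).\]
\end{prop}
\begin{proof}
Put $t=mL(\rho)\geq1$. We have $\ell\leq(n-1)t\,\ell_1$ on $\pi_1(S)$. By Lemma \ref{lem:push},
\[\ell(\nu)\leq Ct\Big(\ell_1(\nu)+\sum_i\kappa_{\alpha_i}\,i(\nu,\alpha_i)\Big)\]
holds for closed geodesics $\nu$ of $\Sigma$. By density it holds for all currents. Take $\nu=\mu_\rho$. Theorem \ref{thm:GB} gives $\ell_1(\mu_\rho)\leq C$, and $i(\mu_\rho,\alpha_i)=\ell(\alpha_i)$. To conclude, note that $\min_k\ell_k(\alpha_i)\geq\ell(\alpha_i)/(nq(\bL))$, and that $\ell\log^+(1/\ell)\leq1$ for all $\ell>0$.
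\end{proof}

\subsection{The canonical area}
For $n=3$, the curve $\xi^1$ bounds a convex domain $\Omega$ with $\Omega/\rho(\Gamma)\cong\Sigma$. The \emph{canonical area} $\Area_c(\rho)$ of \cite[Definition 3.1]{Sun20} is the Busemann area of $S\subset\Sigma$ for the Hilbert metric. When $m>0$ it is half the Busemann area of $\Sigma$.

\begin{prop}\label{prop:canonical}
We have $\Area/C\leq\Area_c\leq C\Area$. Moreover, $\Area_c/\Area$ tends uniformly to a positive constant as $\Area\to\infty$.
\end{prop}
\begin{proof}
We begin with a computation of Crofton type. In an affine chart containing $\overline\Omega$, let $\phi_y$ be an affine function that vanishes on the tangent line $\xi^2(y)$ and is positive on $\Omega$. Both $\phi_y$ and $\partial_y\phi_y$ vanish at $\xi^1(y)$. So $G_y:=\partial_y\log\phi_y$ is constant on each chord ending at $\xi^1(y)$, and $\omega_1=|dG_y|\,dy$.

Push $\omega_1\times\omega_1$ forward by sending two crossing chords to their common point. The resulting measure $\lambda$ on $\Sigma$ has mass $4\Area(\rho)$. Its density at $p$ is $\iint|d_pG_y\wedge d_pG_{y'}|\,dy\,dy'$. Now $d_pG_y$ is the velocity of the curve $y\mapsto d_p\log\phi_y$. Up to sign, this curve bounds the polar body $K$ of $\Omega-p$. So the density is twice the area of $K-K$. Since $\frac12(K-K)$ is the dual unit ball of the Hilbert norm, $\lambda$ is a fixed multiple of the Holmes--Thompson area.

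Hence the Busemann measure is $\beta\lambda$, where $\beta(\Omega,p)$ is a positive continuous function on the space of projective classes of pointed properly convex domains. That space is compact \cite{Ben60}, which proves the first claim.

By \cite{BH13,BH14}, the Blaschke metric is uniformly comparable to the Hilbert metric. Its curvature is a non-positive continuous function on the same compact space, and vanishes only when $\Omega$ is a triangle. Let $\beta_0$ be the value of $\beta$ at the triangle. On $\{|\beta-\beta_0|\geq\varepsilon\}$ the curvature is bounded away from $0$. By the Gauss--Bonnet theorem, the $\lambda$-measure of this part of $\Sigma$ is bounded in terms of $\varepsilon$ and $S$. The second claim follows.
\end{proof}

\section{Goldman symplectic volume form}
\subsection{Coordinates}
Let $P$ be a pair of pants, cut into two ideal triangles. The vertices of the lifted triangulation form a cyclically ordered set $\mathcal V$. By \cite{FG06}, the logarithms of the triple ratios and edge functions identify the space of representations of $\pi_1(P)$ equipped with an equivariant positive map on $\mathcal V$ with $\R^{n^2-1}$. Denote these coordinates by $\bx_P$. Boundary holonomies have positive eigenvalues. The $3(n-1)$ boundary simple root lengths are independent linear functions of $\bx_P$. We complete them to a linear coordinate system by $\by_P\in\R^{(n-1)(n-2)}$.

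Let $\gamma_1,\dots,\gamma_N$ be a pants decomposition of $S$, where $N=3g-3+m$. Put $l_j=(\ell_k(\gamma_j))_k$, and let $\theta_j\in\R^{n-1}$ be the shear invariants along $\gamma_j$. By \cite[Section 7]{FG06} and \cite{BD14,Zha15}, the map $\rho\mapsto\bx=(\by_P,l_j,\theta_j)$ is a diffeomorphism from $\Pos_n(S)(\bL)$ onto the cone
\[\mathcal C=\R^{(n-1)(n-2)(2g-2+m)}\times\R_{>0}^{(n-1)N}\times\R^{(n-1)N}\subset\R^{2d}.\]
Write $\bx\mapsto\rho_\bx$ for its inverse. Twisting along $\gamma_j$ by $\operatorname{diag}(e^{a_1},\dots,e^{a_n})$, in the eigenbasis of $\rho(\gamma_j)$, adds $(a_k-a_{k+1})_k$ to $\theta_j$ and fixes the other coordinates. In particular the Dehn twist adds $\pm l_j$.

\begin{prop}\label{prop:volume}
The Goldman symplectic volume form is $c_0\,d\bx$, where $c_0>0$ does not depend on $\bL$.
\end{prop}
\begin{proof}
By \cite{Gol86}, the twists are the Hamiltonian flows of the linear functions of the $l_j$. By \cite{CJK20}, symplectic reduction by these flows gives the product of the Goldman forms of the pairs of pants. On a pair of pants, the Goldman brackets of the coordinates $\bx_P$ are constant \cite{Sun21,BK23}. So the brackets $\{\by,\by\}$ and $\{l,\theta\}$ are constant, while $\{l,l\}$ and $\{l,\by\}$ vanish. The Pfaffian of the Poisson matrix does not involve the remaining brackets.
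\end{proof}

The holonomy is recovered from the exponentials of $\bx$ and $\bL$ by rational operations, and so are the reflections $\rho(r_i)$. Hence for $\eta\in\Gamma$, the number $e^{\ell(\eta)}$ is a continuous semialgebraic function of these exponentials.

A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[Section 2.6]{BCR98}. We make the domain closed by adjoining as variables the inverses of the exponentials, and the numbers $1/(e^l-1)$ for all entries $l$ of $\bL,l_1,\dots,l_N$. If $l_{\min}$ is the least of these entries, we obtain
\begin{equation}\label{eq:poly}
\ell(\eta)\leq C_\eta\big(1+|\bx|+|\bL|+\log^+(1/l_{\min})\big).
\end{equation}

\subsection{Bounding coordinates by lengths}
Let $a,b$ be boundary elements that generate $\pi_1(P)$ and fix the two ends $p_a,p_b\in\mathcal V$ of an edge. Replacing them by their inverses if necessary, assume that $ap_b>p_b$ and $bp_a>p_b$ in $\mathcal V\setminus\{p_a\}$. In a basis adapted to $(p_a,p_b)$, (T2) shows that their holonomies are
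\[A=u\Delta,\qquad B=v^\top\Delta',\]
with $u,v\in U_{>0}$ and $\Delta,\Delta'$ positive diagonal. Rescale the basis so that all $u_{k,k+1}=1$. The resulting \emph{normal form} $\rho_P$ is a continuous semialgebraic function of the exponentials of $\bx_P\in\R^{n^2-1}$.

\begin{lem}\label{lem:pants}
The following hold for all $\bx_P\in\R^{n^2-1}$.
\begin{enumerate}
\item $|\bx_P|\leq C(1+\ell(a)+\ell(b)+\ell(ab))$.
\item Every elementary matrix $E_{ij}$ is a linear combination of words of length at most $n^2$ in $A,B$, with coefficients bounded by $e^{C(1+|\bx_P|)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We first show that $\ell(a)+\ell(b)+\ell(ab)$ is a proper function. Take a sequence on which it is bounded. Then $\Delta^{\pm1}$ and $\Delta'^{\pm1}$ are bounded, and so is $A$ by (T3). All entries of $A$ and $B$ are non-negative, so
\[A_{k,k+1}B_{k+1,k}\leq\tr(AB)\leq ne^{\ell(ab)}.\]
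By (T3) again, $B$ is bounded. After passing to a subsequence, the normal forms converge to a representation $\rho_\infty$.

Every $z\in\mathcal V\setminus\{p_a\}$ lies between $a^{-j}p_b$ and $a^jp_b$ for some $j$, and $u(a^{\pm j}p_b)=A^{\pm j}\Delta^{\mp j}$ is bounded along the sequence. In $U_{\geq0}$, the entries of a factor are at most those of the product. So $u(z)$ is bounded. After passing to a further subsequence, every $u(z)$ converges.

In the limit, $u(z)^{-1}u(z')\in U_{\geq0}$ for $z<z'$. Both ends of some translate $(\gamma p_a,\gamma p_b)$ lie between $z$ and $z'$. The limit flags at these ends are $\rho_\infty(\gamma)F_\pm$, which are transverse. By (T1), $u(z)^{-1}u(z')\in U_{>0}$. So the limit map is positive and $\bx_P$ converges. This proves properness.

Now the maximum of $e^{\|\bx_P\|_\infty}$ on the set $\{e^{\ell(a)+\ell(b)+\ell(ab)}\leq T\}$ is a finite semialgebraic function of $T$, for large $T$. It is therefore bounded by a power of $T$, which gives (1).

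(2) The matrix $AB$ is totally positive, so it has distinct real eigenvalues. By \cite[Theorems 1.13 and 1.14]{FG06}, the positive map $\xi$ extends to the fixed points of the conjugates of $ab$. A subspace of $\mathbb C^n$ invariant under $\rho_P$ is a sum of eigenlines of $AB$. So it either contains $\xi^1((ab)^+)$ or lies in $\xi^{n-1}((ab)^-)$. The same then holds for all translates of this line or hyperplane. In a positive $n$-tuple of flags, the lines span and the hyperplanes meet in $0$. Hence $\rho_P$ is absolutely irreducible.

By Burnside's theorem, the words of length at most $n^2$ span the matrix algebra. The least norm of a coefficient vector expressing $E_{ij}$ is a continuous semialgebraic function of the exponentials of $\pm\bx_P$. So it grows at most polynomially in them.
\end{proof}

For each $\gamma_j$, choose a lift to the universal cover. Let $\Pi\cong\pi_1(P)$ and $\Pi'\cong\pi_1(P')$ be the stabilizers of the two adjacent lifted pairs of pants. Let $\mathcal G_j$ be the finite set of products $ww'$, where $w\in\Pi$ and $w'\in\Pi'$ are words of length at most $n^2$ in the chosen generators. These curves cross no pants curve other than $\gamma_j$. Their lengths depend only on $\bx_P$, $\bx_{P'}$ and $\theta_j$. For a finite set $\mathcal G$ of curves, write $\ell(\mathcal G)=\max_{\eta\in\mathcal G}\ell(\eta)$.

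\begin{lem}\label{lem:twist}
Fix $\bx_P$, $\bx_{P'}$ and $K\geq0$. The set of $\theta_j$ for which $\ell(\mathcal G_j)\leq K$ has diameter at most $C(1+K+|\bx_P|+|\bx_{P'}|)$.
\end{lem}
\begin{proof}
Conjugate $\rho$ so that $\rho|_\Pi=\rho_P$ and $\rho|_{\Pi'}=T\rho_{P'}T^{-1}$, where $T=T(\theta_j)$. For $ww'\in\mathcal G_j$,
\[|\tr(\rho_P(w)\,T\rho_{P'}(w')\,T^{-1})|\leq ne^K.\]
By Lemma \ref{lem:pants}(2), taking linear combinations bounds the same traces with elementary matrices in place of the words. These are all the products of an entry of $T$ with an entry of $T^{-1}$. Hence
\[\log(\|T\|\,\|T^{-1}\|)\leq K+C(1+|\bx_P|+|\bx_{P'}|).\]
For two values $\theta,\theta'$ in the set, $T(\theta)T(\theta')^{-1}$ is the twist by $\theta-\theta'$. So the entries of $\theta-\theta'$ are logarithms of ratios of its eigenvalues, and are bounded by twice the right side.
\end{proof}

\section{Goldman symplectic volume of $\AH^t_n$ and $\RH^t_n$}
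\subsection{Short markings}
Fix one \emph{standard} pants decomposition in each of the finitely many $\Mod(S)$-orbits. For a current $\nu$, let $\sys(\nu)$ be the infimum of $i(\nu,\delta)$ over essential non-peripheral simple closed curves $\delta\subset S$. It is $\infty$ if $S$ is a pair of pants. Put $\sys(\rho)=\sys(\mu_\rho)$.

By Bers' theorem, every hyperbolic metric on $\Sigma$ has a pants decomposition with lengths bounded in terms of $\Sigma$. By the collar lemma, there is $\varepsilon_0>0$ such that this decomposition contains every simple closed geodesic of length at most $\pi\varepsilon_0^2$. See \cite{Bus92} for both.

\begin{prop}\label{prop:marking}
Let $s\geq\max(1,|\bL|)$ and $\Area(\rho)\leq s^2$. After replacing $\rho$ by a $\Mod(S)$-translate, there is a standard pants decomposition such that
\begin{equation}\label{eq:short}
\ell(\gamma_j)\leq Cs,\qquad\ell(\eta)\leq C_\eta\Big(s+\sum_{j:\,i(\eta,\gamma_j)>0}\frac{s^2}{\ell(\gamma_j)}\Big)
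\end{equation}
for all $j$ and all closed curves $\eta\subset S$. If $\sys(\rho)<\varepsilon s$ with $\varepsilon\leq\varepsilon_0$, we may also require $\ell(\gamma_j)\leq\varepsilon s$ for some $j$. The constants do not depend on $\varepsilon$.
\end{prop}
\begin{proof}
\emph{Step 1: a flat metric.} We use the square complex dual to a filling curve. Since $i(\mu_\rho,\cdot)$ is positive on non-zero currents, density and compactness give a closed geodesic $\beta$ and a weight $w>0$ with
\[\tfrac12\ell(\eta)\leq w\,i(\beta,\eta)\leq2\ell(\eta)\quad(\eta\in\Gamma),\qquad w^2i(\beta,\beta)\leq2s^2.\]
In particular $\beta$ fills $\Sigma$. Perturb it slightly so that $\beta\cup\partial S$ has only transverse double points. The dual cell decomposition has one quadrilateral for each double point. Make each quadrilateral a Euclidean square of side $w$.

In this metric $\partial S$ has length $w\,i(\beta,\partial S)\leq2s$. The total area is at most $w^2i(\beta,\beta)+(w\,i(\beta,\partial S))^2\leq6s^2$. A loop $\eta$ of length $\lambda$ is homotopic to an edge loop of length at most $2\lambda$, which meets $\beta$ at most $2\lambda/w$ times. Hence $\ell(\eta)\leq4\lambda$.

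Cut along each $\alpha_i$ and insert a flat cylinder of modulus $\varepsilon_0^{-2}$. If $\sys(\rho)<\varepsilon s$, choose a simple non-peripheral $\delta\subset S$ with $\ell(\delta)\leq\varepsilon s$. Running parallel to the dual edges, it has an embedded polygonal representative of length at most $2w\,i(\beta,\delta)\leq4\varepsilon s$. Insert a flat cylinder of modulus $\varepsilon^{-2}$ along it.

Collapsing the cylinders does not increase lengths. So we obtain a piecewise Euclidean metric $h$ on $\Sigma$ of area at most $Cs^2$, in which every loop $\eta$ has length at least $\ell(\eta)/4$.

\emph{Step 2: a conformal model.} Consider the hyperbolic metric conformal to $h$. The core of an annulus of modulus $M$ has geodesic length at most $\pi/M$. So a Bers decomposition contains the $\alpha_i$, and also $\delta$ if it was chosen. It restricts to a pants decomposition of $S$.

The collars of the pants curves are conformally flat cylinders whose moduli are bounded below. After slightly shrinking them, the complementary pieces are uniformly bi-Lipschitz to a fixed Riemannian pair of pants $P_0$. Hence, after a change of marking, there is a piecewise smooth $C$-quasiconformal embedding $S_0\to(\Sigma,h)$ homotopic to the inclusion of $S$. Here $S_0$ consists of copies of $P_0$ joined, according to a standard decomposition, by flat cylinders of circumference $1$ and heights $M_j\geq1$. Whole twists are absorbed by the marking, and fractional twists by the constant $C$.

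Let $\varphi^2$ be the Jacobian of this embedding. Then $\int_{S_0}\varphi^2\leq Cs^2$, and $\ell(\eta)\leq C\int_\eta\varphi$ for loops in general position.

\emph{Step 3: length and area.} Average the last inequality over the circles of the $j$-th cylinder. The Cauchy--Schwarz inequality gives $\ell(\gamma_j)^2\leq Cs^2/M_j$.

Represent $\eta$ by an immersed loop that is fixed in the copies of $P_0$ and crosses the $j$-th cylinder vertically $i(\eta,\gamma_j)$ times. Thicken it to an immersed band of parallel loops, whose width and multiplicity depend only on $\eta$. Averaging over the band gives
\[\ell(\eta)^2\leq C_\eta s^2\Big(1+\sum_ji(\eta,\gamma_j)M_j\Big).\]
These two estimates imply \eqref{eq:short}.
\end{proof}

\subsection{Upper bounds}
The integral below is of the kind that appears in the Masur--Veech finiteness theorem for flat surfaces.

\begin{thm}\label{thm:upper}
Let $s\geq\max(1,|\bL|)$ and $0<\varepsilon\leq\varepsilon_0$. In $\mathcal H_n(S)(\bL)$ we have
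\begin{equation}\label{eq:upper}
\Vol\{\Area\leq s^2\}\leq Cs^{2d},\qquad\Vol\{\Area\leq s^2,\ \sys<\varepsilon s\}\leq C\varepsilon^2s^{2d}.
\end{equation}
Consequently, statements (1) and (2) of Theorem \ref{thm:main} hold.
\end{thm}
\begin{proof}
By Propositions \ref{prop:volume} and \ref{prop:marking}, it suffices to fix a standard decomposition and bound the Lebesgue measure, modulo Dehn twists, of the set of $\bx$ satisfying \eqref{eq:short}.

On this set $|l_j|\leq Cs$, and Lemma \ref{lem:pants}(1) gives $|\bx_P|\leq Cs$. Fix all $\by_P$ and $l_j$. By Lemma \ref{lem:twist}, each $\theta_j$ lies in a ball of radius $Cs^2/|l_j|$. The image of this ball in $\R^{n-1}/\mathbb Zl_j$ has volume at most $C|l_j|(s^2/|l_j|)^{n-2}$. For $\lambda>0$, polar coordinates in $\R^{n-1}$ give
\[\int_{|l|\leq\lambda s}|l|\Big(\frac{s^2}{|l|}\Big)^{n-2}dl=Cs^{2n-4}\int_0^{\lambda s}r\,dr\leq C\lambda^2s^{2n-2}.\]
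So each pants curve contributes a factor $Cs^{2(n-1)}$, and each pair of pants a factor $Cs^{(n-1)(n-2)}$. Since
\[2(n-1)(3g-3+m)+(n-1)(n-2)(2g-2+m)=2d,\]
the first bound follows. For the second, one pants curve has $\lambda=\varepsilon$.

Taking $s^2=t+|\bL|^2$ gives statement (2). Statement (1) follows from (2), Proposition \ref{prop:ratio} and the inequality $q(\bL)\leq mL$.
\end{proof}

\subsection{Lower bound}
We use a linear version of Zhang's theorem on internal sequences \cite{Zha15}, which is also the tool of \cite{AKKLJ26}.

\begin{prop}\label{prop:lower}
For every $\bL$ and all sufficiently large $t$, we have $\Vol\AH^t_n(S)(\bL)\geq t^d/C$.
\end{prop}
\begin{proof}
For a small $\varepsilon>0$, let $\mathcal B_s\subset\mathcal C$ be defined by
\[s\leq|\by_P|\leq2s,\qquad l_j\in[\varepsilon s/2,\varepsilon s]^{n-1},\qquad\theta_j\in[0,\varepsilon s/4]^{n-1}.\]
Since $n\geq3$, its measure is a positive multiple of $s^{2d}$.

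Let $\bx\in\mathcal B_s$, and let $\delta\subset S$ be a simple closed geodesic that crosses a pants curve. It contains a simple essential arc in some pair of pants $P$. This arc and the boundary components that it touches form a spine of $P$. Up to isotopy there are six such spines. So $a$, $b$ and $ab$ are represented by loops with boundedly many edges of the spine. Each edge has $\mu_\rho$-length at most $2\ell(\delta)+2\ell(\partial P)$. By Lemma \ref{lem:pants}(1),
\[s\leq C(1+\ell(\delta)+\varepsilon s+|\bL|).\]
Fix $\varepsilon$ small in terms of $n$ and $S$. For large $s$ we get $\ell(\delta)>n\varepsilon s$.

Thus the $\gamma_j$ are exactly the non-peripheral simple curves of length at most $n\varepsilon s$. A mapping class that takes a point of $\mathcal B_s$ into $\mathcal B_s$ must preserve the pants decomposition. The group generated by the Dehn twists along the $\gamma_j$ has finite index in the stabilizer, and each of its orbits meets $\mathcal B_s$ at most once. So the image of $\mathcal B_s$ in $\mathcal H_n(S)(\bL)$ has volume at least $s^{2d}/C$.

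Finally, let $\eta_0$ be a fixed curve filling $\Sigma$. By compactness, $\Area(\rho)\leq C\ell(\eta_0)^2$. By \eqref{eq:poly}, this is at most $Cs^2$ on $\mathcal B_s$ once $s$ is large in terms of $\bL$.
\end{proof}

\section{The thick part of $\AH^t_n$ and the top term}
It remains to prove that the limit exists. By \eqref{eq:upper} the thin part is negligible. On the thick part we rescale the coordinates and apply dominated convergence. The first lemma is a variant of a result of Burger, Iozzi, Parreau and Pozzetti \cite{BIPP21}. Write $|\delta|$ for the length of $\delta$ in the fixed hyperbolic metric.

\begin{lem}\label{lem:sys}
Suppose that $\nu_s\to\nu$ as unoriented currents. Then $\sys(\nu_s)\to\sys(\nu)$. If $\sys(\nu)>0$, there is $c>0$ such that $i(\nu_s,\delta)\geq c|\delta|$ for all large $s$ and all non-peripheral simple closed geodesics $\delta\subset S$.
\end{lem}
\begin{proof}
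If $\sys(\nu)=0$, the claim follows from upper semicontinuity. Assume $\sys(\nu)>0$. The measured laminations of unit length in the interior of $S$ form a compact set. So for the second claim it suffices to show $i(\nu,\lambda)>0$ for each of them. The first claim then follows, because only finitely many curves compete for the infimum.

Suppose $i(\nu,\lambda)=0$. We may assume that $\lambda$ is minimal, and it is not a closed curve. No geodesic in the support of $\nu$ crosses $\lambda$. Atoms of currents are closed geodesics, so leaf segments of $\lambda$ have $\nu$-length $0$. Likewise, the $\nu$-length of a transversal $\sigma$ tends to $0$ as $\sigma$ shrinks to a point of $\lambda$.

Cut the leaves of $\lambda$ at $\sigma$. Either some segment joins the two sides of $\sigma$, or each side is joined to itself by a segment. In both cases we get a simple closed curve $\delta$ from at most two leaf segments and two subarcs of $\sigma$, with no reversal of direction at $\sigma$. As $\sigma$ shrinks the segments become long. So $\delta$ is essential and its geodesic representative is close to $\lambda$, hence non-peripheral. But $i(\nu,\delta)\to0$, which is a contradiction.
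\end{proof}

\begin{thm}\label{thm:limit}
For every $\bL$, the limit of $t^{-d}\Vol\AH^t_n(S)(\bL)$ as $t\to\infty$ exists and lies in $[1/C,C]$. For $n=3$, this and Theorem \ref{thm:main}(2) also hold for the canonical area.
\end{thm}
\begin{proof}
Fix $\bL$ and one pants decomposition, and write $t=s^2$.

\emph{Step 1: limits along rays.} Let $\bx\in\mathcal C$ and $\eta\in\Gamma$. As a function of $e^s$, the value of $e^{\ell(\eta)}$ at $\rho_{s\bx}$ is definable in the real field with all power functions. By Miller \cite{Mil94}, a positive function definable there is asymptotic to a constant times a power. So $\ell(\eta)/s$ converges.

By compactness and Otal's theorem, $\mu_{\rho_{s\bx}}/s$ converges to an unoriented current $\nu_\bx$, possibly zero. It is a measurable function of $\bx$, and $\nu_{\lambda\bx}=\lambda\nu_\bx$ for $\lambda>0$.

\emph{Step 2: unfolding.} Fix $0<\varepsilon\leq\varepsilon_0$, and let $V_\varepsilon(s)$ be the volume of the thick part $\{\Area\leq s^2,\ \sys\geq\varepsilon s\}$. Let $\mathcal G$ be a finite set of curves in $S$ containing the $\gamma_j$, the sets $\mathcal G_j$, and the curves $a,b,ab$ of every pair of pants. Unless $S$ is a pair of pants, in which case $\Mod(S)$ is trivial, we also include non-peripheral simple curves that fill $S$.

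By \eqref{eq:short}, there is $K=K(\varepsilon)$ such that for large $s$, every point of the thick part has a marking with $\ell(\mathcal G)\leq Ks$. With all quantities evaluated at $\rho_{s\bx}$, put
\begin{align*}
\mathcal U_s&=\{\bx\in\mathcal C:\Area\leq s^2,\ \sys\geq\varepsilon s,\ \ell(\mathcal G)\leq Ks\},\\
\mathcal N_s(\bx)&=\#\{\phi\in\Mod(S):\ell(\phi\mathcal G)\leq Ks\}.
\end{align*}
On $\mathcal U_s$ we have $1\leq\mathcal N_s<\infty$. By Proposition \ref{prop:volume},
\begin{equation}\label{eq:unfold}
s^{-2d}V_\varepsilon(s)=c_0\int_{\mathcal U_s}\frac{d\bx}{\mathcal N_s(\bx)}.
\end{equation}

\emph{Step 3: domination.} By Lemma \ref{lem:pants}(1), the coordinates $\by_P$ and $l_j$ are bounded on $\mathcal U_s$, uniformly in $s\geq1$. Use \eqref{eq:poly} to bound $\ell(\mathcal G_j)$ at the point obtained from $s\bx$ by setting all twists equal to $0$. Compare that point with $s\bx$ by Lemma \ref{lem:twist}, and divide by $s$. On $\mathcal U_s$ we get
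\[|\theta_j|\leq K'\big(1+\log^+(1/l_{\min})\big),\]
where $K'$ does not depend on $s$. So all the $\mathcal U_s$ lie in one set of finite measure.

\emph{Step 4: pointwise convergence.} The functions $i(\nu_\bx,\nu_\bx)$, $\sys(\nu_\bx)$ and $i(\nu_\bx,\eta)$ are homogeneous of positive degree in $\bx$. So their level sets at positive real values have measure zero. Hence for almost every $\bx$,
\[i(\nu_\bx,\nu_\bx)\neq1,\qquad\sys(\nu_\bx)\neq\varepsilon,\qquad i(\nu_\bx,\eta)\neq K\ \text{ for all }\eta.\]
By Step 1 and Lemma \ref{lem:sys}, such a point lies in $\mathcal U_s$ either for all large $s$ or for no large $s$.

In the first case $\sys(\nu_\bx)>0$. By Lemma \ref{lem:sys}, the mapping classes counted by $\mathcal N_s(\bx)$ send the filling simple curves to curves of bounded hyperbolic length. So for large $s$ they belong to a fixed finite set. For each member $\phi$ of that set, the condition $\ell(\phi\mathcal G)\leq Ks$ is eventually true or eventually false. Thus $\mathcal N_s(\bx)$ is eventually constant.

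By dominated convergence, \eqref{eq:unfold} has a limit as $s\to\infty$. By \eqref{eq:upper}, it differs from $s^{-2d}\Vol\AH^{s^2}_n(S)(\bL)$ by at most $C\varepsilon^2$. Letting $\varepsilon\to0$ shows that the desired limit exists. Theorem \ref{thm:upper} and Proposition \ref{prop:lower} place it in $[1/C,C]$.

Finally, let $n=3$. The first part of Proposition \ref{prop:canonical} transfers the upper bound to the canonical area. By the second part there is $c>0$ such that, for every $\varepsilon>0$ and all large $t$,
\[\{\Area\leq(1-\varepsilon)ct\}\subset\{\Area_c\leq t\}\subset\{\Area\leq(1+\varepsilon)ct\}.\]
This transfers the limit and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{AKKLJ26}
\bibitem[AKKLJ26]{AKKLJ26} H. An, H. Kim, M. Kim, S. Lee, H. Jung, \emph{The thick part of the $\mathrm{PSL}_n(\R)$-Hitchin--Riemann moduli space has infinite volume}, arXiv:2607.06554.
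\bibitem[BH13]{BH13} Y. Benoist, D. Hulin, \emph{Cubic differentials and finite volume convex projective surfaces}, Geom. Topol. 17 (2013).
\bibitem[BH14]{BH14} Y. Benoist, D. Hulin, \emph{Cubic differentials and hyperbolic convex sets}, J. Differential Geom. 98 (2014).
\bibitem[Ben60]{Ben60} J.-P. Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960).
\bibitem[BK23]{BK23} M. Bertola, D. Korotkin, \emph{Extended Goldman symplectic structure in Fock--Goncharov coordinates}, J. Differential Geom. 124 (2023).
\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[Bon88]{Bon88} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).
\bibitem[BD14]{BD14} F. Bonahon, G. Dreyer, \emph{Parameterizing Hitchin components}, Duke Math. J. 163 (2014).
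\bibitem[BCLS18]{BCLS18} M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, \emph{Simple root flows for Hitchin representations}, Geom. Dedicata 192 (2018).
\bibitem[BIPP21]{BIPP21} M. Burger, A. Iozzi, A. Parreau, M. B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. Lond. Math. Soc. 123 (2021).
\bibitem[Bus92]{Bus92} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem[Cao26]{Cao26} S. Cao, \emph{Localization and recursion of weighted Goldman volume on $\mathrm{SL}(3,\R)$-Hitchin component}, arXiv:2610.37317.
\bibitem[CJ23]{CJ23} S. Choi, H. Jung, \emph{The volumes of the Hitchin--Riemann moduli spaces are infinite}, arXiv:2305.10093.
\bibitem[CJK20]{CJK20} S. Choi, H. Jung, H. C. Kim, \emph{Symplectic coordinates on $\mathrm{PSL}_3(\R)$-Hitchin components}, Pure Appl. Math. Q. 16 (2020).
\bibitem[FG06]{FG06} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
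\bibitem[Gol86]{Gol86} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).
\bibitem[GW12]{GW12} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem[Lab06]{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem[LM09]{LM09} F. Labourie, G. McShane, \emph{Cross ratios and identities for higher Teichm\"uller--Thurston theory}, Duke Math. J. 149 (2009).
\bibitem[LLSS26]{LLSS26} Li, Liu, Su, Sun, preprint (2026), as cited in \cite[Section 1.1]{Cao26}.
\bibitem[Lus94]{Lus94} G. Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Progr. Math. 123, 1994.
\bibitem[MZ19]{MZ19} G. Martone, T. Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. 94 (2019).
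\bibitem[Mil94]{Mil94} C. Miller, \emph{Expansions of the real field with power functions}, Ann. Pure Appl. Logic 68 (1994).
\bibitem[Mir07]{Mir07} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).
\bibitem[Ota90]{Ota90} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).
\bibitem[Sig72]{Sig72} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).
\bibitem[Sun20]{Sun20} Z. Sun, \emph{Volume of the moduli space of unmarked bounded positive convex $\mathbb{RP}^2$ structures}, arXiv:2001.01295.
\bibitem[Sun21]{Sun21} Z. Sun, \emph{Rank $n$ swapping algebra for $\PGL_n$ Fock--Goncharov $\mathcal X$ moduli space}, Math. Ann. 380 (2021).
\bibitem[Zha15]{Zha15} T. Zhang, \emph{Degeneration of Hitchin representations along internal sequences}, Geom. Funct. Anal. 25 (2015).
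\end{thebibliography}

\end{document}
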